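\documentclass{article}
\usepackage{mathpazo}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor,mdframed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sz}{\mathrm{size}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\title{A $14$-Approximation Algorithm for Non-Uniform $k$-Center\\ with Any Fixed Number of Radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

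\begin{document}
\maketitle

\begin{abstract}
\noindent In the non-uniform $k$-center problem, clients in a metric space must be covered by $k_1$ balls of radius $r_1$, $k_2$ balls of radius $r_2$, and so on up to $r_t$. All radii may be multiplied by a common factor, which is to be minimized.

Chakrabarty, Goyal, and Krishnaswamy introduced the problem in 2016. They ruled out a constant approximation for unbounded $t$ and conjectured that one exists for every fixed $t$. A constant is easy to obtain with a few extra centers. With the budgets respected exactly, it was known for $t\le 4$.

We prove the conjecture, with a factor that does not depend on $t$: there is a deterministic $14$-approximation algorithm running in time $n^{O(t^2)}$. The exponent must grow with $t$ unless $\mathrm{FPT}=\mathrm{W}[1]$. The algorithm chooses some balls by dynamic programming and the others by LP rounding. Its main new ingredient decouples these two parts. We compute in advance a short list of fractional covers of the whole instance, and show that one of them stays within all budgets once the correct dynamic programming choices are removed from it.
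\end{abstract}

\section{Introduction}

In most center-based clustering problems, opening slightly more centers than allowed is much easier than respecting the budget. Many algorithms therefore have two stages. The first finds a \emph{pseudo-solution} with a small surplus of centers, and the second removes the surplus. For $k$-median, Li and Svensson~\cite{LS16} removed a constant surplus. Cohen-Addad, Grandoni, Lee, Schwiegelshohn, and Svensson~\cite{CGLSS25} removed a logarithmic one and obtained a $(2+\eps)$-approximation. Their argument is a dichotomy: either the optimum can spare a few centers, or the instance is stable and a different algorithm applies. A recent preprint~\cite{OAI26}, building on~\cite{BGHLWW26,LS16}, reaches the hardness threshold $1+2/e$ for $k$-median up to any $\eps>0$.

Far less is understood about the second stage when there are several kinds of centers, of different power, each with its own budget. Here the surplus has stood in the way of \emph{any} constant approximation. The basic problem of this kind is \emph{non-uniform $k$-center} (NUkC), due to Chakrabarty, Goyal, and Krishnaswamy~\cite{CGK16}. The input consists of clients $D$, candidate centers $F$,\footnote{The original definition has $F=D$. We do not need this assumption.} a metric $d$ on $D\cup F$, radii $r_1>\dots>r_t\ge 0$, and integer budgets $k_1,\dots,k_t$. A solution consists of sets $S_i\subseteq F$ with $|S_i|\le k_i$. Its \emph{dilation} is the least $\alpha\ge0$ such that
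\[
D=\bigcup_{i=1}^t\ \bigcup_{c\in S_i}\{p\in D: d(p,c)\le \alpha r_i\}.
\]
We write $\opt$ for the minimum dilation, which we assume is finite, and put $n=|D|+|F|$. For $F=D$, the case $t=1$ is $k$-center, and the case $t=2$, $r_2=0$ is $k$-center with outliers.

If $t$ is part of the input, no constant approximation exists unless $\mathrm{P}=\mathrm{NP}$~\cite{CGK16}. The same paper conjectured that a constant approximation exists for every fixed $t$. Progress has come one radius at a time (Table~\ref{tab:results}), and to our knowledge the conjecture was open for every $t\ge5$.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Reference} & \textbf{Radii} & \textbf{Factor} & \textbf{Technique}\\
\hline\hline
\cite{Gon85,HS86} & $t=1$ & $2$ & greedy\\ \hline
\cite{CGK16} & $t=2$, $r_2=0$ & $2$ & LP rounding\\ \hline
\cite{CGK16} & $t=2$ & $1+\sqrt5$ & LP rounding\\ \hline
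\cite{CN21} & $t=3$, $r_3=0$ & $10$ & round-or-cut\\ \hline
\cite{JRSS22} & $t=3$ & $22$ & reduction to outliers\\ \hline
\cite{IV22} & $t=4$ & $O(1)$ & reduction to a colorful variant\\ \hline
\textbf{Theorem~\ref{thm:main}} & any fixed $t$ & $14$ & precomputed covers + dynamic program\\ \hline
\end{tabular}
\caption{Approximation factors for NUkC with exact budgets. Earlier results are stated for $F=D$.}
\label{tab:results}
\end{table}

\subsection{Our Results}

We prove the conjecture. Throughout, running times omit a factor polynomial in the encoding length of the input.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm for NUkC that runs in time $n^{O(t^2)}$, respects every budget, and returns a solution of dilation at most $14\cdot\opt$.
\end{theorem}

The factor is the same for all $t$, and it improves on the known factor $22$ for $t=3$. Outliers are included, as one more class of radius zero. The theorem concerns the maximum-distance objective and gives no new bound for $k$-median itself.

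The algorithm combines two parts. Section~\ref{sec:pseudo} rounds a fractional solution using at most $t$ extra centers. That part follows known arguments~\cite{CGK16,ABZ17}. Section~\ref{sec:removal} removes the extra centers and is our main contribution.

Because the factor does not depend on $t$, the theorem also gives constant approximations in quasi-polynomial time when the number of radii is unbounded.

\begin{corollary}\label{cor:quasi}
\begin{enumerate}
\item NUkC with any number of radii has a $14$-approximation running in time $n^{O(\log^2(2\Delta))}$, where $\Delta$ is the ratio of the largest radius to the smallest positive radius.
\item Consider covering $D$ by $k\le |F|$ balls with centers in $F$ so as to minimize a given monotone symmetric norm of the vector of radii. For every $\eps\in(0,1/2)$, this problem has a $(14+\eps)$-approximation running in time $n^{O(\log^2(k/\eps))}$.
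\end{enumerate}
\end{corollary}

Finally, Appendix~\ref{sec:hardness} shows that $t$ cannot be taken out of the exponent.

\begin{theorem}\label{thm:hardness}
Unless $\mathrm{FPT}=\mathrm{W}[1]$, NUkC has no constant-factor approximation running in time $f(t)\cdot n^{O(1)}$ for a computable function $f$. This holds even on ultrametrics with $F=D$.
\end{theorem}

\subsection{Related Work}

NUkC is closely related to fire containment on trees. This connection was found in~\cite{CGK16}, where it was combined with the work of Adjiashvili, Baggio, and Zenklusen~\cite{ABZ17} to obtain bicriteria approximations for unbounded $t$. Blauth, N\"obel, and Zenklusen~\cite{BNZ25} later reduced the number of additional centers in such results. Bandyapadhyay~\cite{Ban20} studied perturbation-resilient instances. Norms of the radius vector, as in Corollary~\ref{cor:quasi}, are among the objectives studied by Herold, Kipouridis, and Spoerhase~\cite{HKS25}.

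The closest technical predecessors concern \emph{colorful $k$-center}, which has one radius and several classes of outliers~\cite{JSS20,AAKZ20}. Jia, Sheth, and Svensson~\cite{JSS20} guess the optimal balls that gain the most from being enlarged. They then treat the dense parts of the instance by dynamic programming and the sparse part by an LP. We take this outline from them. Inamdar and Varadarajan~\cite{IV22} also use a colorful problem in their algorithm for four radii.

\subsection{Preliminaries}\label{sec:prelim}

A solution never needs two balls at the same center. We may therefore keep only the $|F|$ largest available balls and discard classes of budget zero. So we assume $t\le\sum_i k_i\le n$.

A \emph{ball} is a pair $B=(c,i)\in F\times[t]$, with \emph{center} $c$ and \emph{level} $i$. A higher level means a smaller radius. For $a\ge1$ we put
\[
aB=\{p\in D: d(p,c)\le a r_i\},
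\]
and we also write $B$ for the client set $1B$. For a family $\cA$ of balls, $a\cA=\bigcup_{B\in\cA}aB$.

A \emph{fractional cover} of $Z\subseteq D$ is a nonnegative vector $x$, indexed by balls, with $\sum_{B\ni p}x_B\ge1$ for all $p\in Z$. Its \emph{size} is the vector $\sz(x)\in\mathbb{R}^t$ whose $i$th coordinate is the total weight of the level-$i$ balls. The size of a family of balls is the size of its indicator vector. We write $x[\cA]$ for the restriction of $x$ to $\cA$, and $\mathbf{k}=(k_1,\dots,k_t)$. Inequalities between vectors, strict or not, hold in every coordinate.

An instance is \emph{separated} if $r_{i+1}\le r_i/2$ for all $i<t$. We will prove the following.

\begin{theorem}\label{thm:separated}
Given a separated instance with $\opt\le1$, one can find a solution of dilation at most $7$ in time $n^{O(t^2)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:separated}]
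The value $\opt$ is either $0$ or of the form $d(p,c)/r_i$ with $r_i>0$. We try each such value $\alpha$. Round every positive $\alpha r_i$ up to the nearest number of the form $\alpha r_1 2^{-a}$, where $a\ge0$ is an integer. Merge classes of equal radius and add their budgets. The resulting instance is separated, and for $\alpha=\opt$ it has a solution of dilation at most $1$. The rounded radius of class $i$ is at most $2\alpha r_i$. Hence a solution of dilation $7$ for the new instance, with its centers distributed among the merged classes, has dilation at most $14\alpha$ in the original one. We return the best solution found.
\end{proof}

\section{Technical Overview}

LP rounding covers all clients within the budgets, except for the neighborhoods of at most $t$ balls. The difficulty is that one of these exceptional balls may contain far more than the smaller balls can cover.

\paragraph{Creating spare balls.}
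Enlarging an optimal ball makes the optimal balls near it redundant, provided that they are no larger. We guess $O(t^2)$ optimal balls for which this gain is greatest. This gives a vector $\tau$ with two properties. We have $3t\tau_j$ spare balls at each level $j$, and no remaining optimal ball has more than $\tau_j$ level-$j$ balls near it. This step plays the role of the stability dichotomy in~\cite{CGLSS25}: the fewer balls the optimum can spare, the more isolated its balls are.

\paragraph{Light and heavy balls.}
A ball is \emph{light} if its neighborhood can be covered using a small share of the spare balls. Light balls are harmless as exceptional balls, so they can be left to the LP. Any other optimal ball is expensive to cover, but is surrounded by a ring that is cheap to cover. We call such balls \emph{heavy}. A heavy ball cannot lie in the ring of another. Heavy balls therefore form a laminar family of regions, on which we can run a dynamic program.

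\paragraph{Decoupling the two parts.}
If the smaller balls are single outliers, the two parts can be separated by counting points. With general radii, light balls straddle the boundaries of the regions. What we save by opening a region then depends on the LP solution, which in turn depends on all the regions we open. Moreover, the saving is a vector with one coordinate per budget. We cannot afford an error at every boundary, since there may be many more regions than spare balls.

We avoid this by solving the LP \emph{before} choosing any region. Give each level a price, and let $x^\lambda$ be a cheapest fractional cover of the entire instance by light balls under the prices $\lambda$. This cover may be far over budget. Let $W$ be the unknown set covered by the heavy optimal balls, and let $b$ count the light optimal balls. The part of $x^\lambda$ that avoids $W$ could be exchanged for the light optimal balls. Its size $v^\lambda$ therefore satisfies
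\[
\lambda\cdot v^\lambda\le\lambda\cdot b.
\]
This holds for every $\lambda$. By the minimax theorem, some convex combination of the vectors $v^\lambda$ is at most $b$ in all coordinates, and by Carath\'eodory's theorem $t+1$ of them suffice. We enumerate such combinations on a grid, which requires no knowledge of $W$. Once the fractional cover is fixed, the savings of disjoint regions simply add up, and the dynamic program applies.

\section{$5$-Approximation with $t$ Extra Centers}\label{sec:pseudo}

From now on the instance is separated. The next lemma combines the reduction to a tree from~\cite{CGK16} with the bound on fractional vertices from~\cite{ABZ17}. We include a proof because we need the extra balls to lie in the support of the given cover.

\begin{lemma}\label{lem:round}
Given a fractional cover $x$ of $Z\subseteq D$, one can find in polynomial time families $\cA$ and $\cE$ of balls in the support of $x$ such that
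\[
\sz(\cA)\le\sz(x),\qquad |\cE|\le t,\qquad Z\subseteq 5\cA\cup5\cE.
\]
\end{lemma}

\begin{proof}
For $p\in Z$ and $0\le i\le t$, let $g_i(p)$ be the total weight of the balls of level at most $i$ that contain $p$. Thus $g_0(p)=0$ and $g_t(p)\ge1$.

\paragraph{Building a forest.}
Let $N_{t+1}=Z$. For $i=t,\dots,1$, scan $N_{i+1}$ in nonincreasing order of $g_i$. Add a point to $N_i$ if it is at distance more than $2r_i$ from all points added so far. Every $q\in N_{i+1}$ then has a representative $\pi_i(q)\in N_i$ with
\begin{equation}\label{eq:rep}
d(q,\pi_i(q))\le2r_i\qquad\text{and}\qquad g_i(\pi_i(q))\ge g_i(q),
\end{equation}
where $\pi_i(q)=q$ for $q\in N_i$. The forest has a node $(p,i)$ for every $i\in[t+1]$ and $p\in N_i$, and the parent of $(q,i+1)$ is $(\pi_i(q),i)$. Its leaves correspond to the clients of $Z$. A leaf below $(p,i)$ is within distance $2\sum_{j\ge i}r_j\le4r_i$ of $p$.

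Give the internal node $(p,i)$ the weight $y_{(p,i)}=g_i(p)-g_{i-1}(p)$. A level-$i$ ball contains at most one point of $N_i$, so the weights at level $i$ sum to at most $\sz(x)_i$. Consider a leaf $p_{t+1}$ with ancestors $(p_t,t),\dots,(p_1,1)$. By~\eqref{eq:rep},
\[
\sum_{i=1}^t y_{(p_i,i)}\ \ge\ \sum_{i=1}^t\bigl(g_i(p_{i+1})-g_{i-1}(p_i)\bigr)\ =\ g_t(p_{t+1})\ \ge\ 1.
\]

\paragraph{Rounding on the forest.}
Consider the polytope of vectors $z\ge0$ that vanish outside the support of $y$, sum to at least $1$ on every root-to-leaf path, and sum to at most $\sz(x)_i$ at each level $i$. It contains $y$. Compute a vertex $z$. Call a node $u$ \emph{topmost} if $z_u>0$ and $z$ vanishes on all proper ancestors of $u$. Every leaf has exactly one topmost ancestor.

We claim that at most $t$ topmost nodes have $z_u<1$. For such a node, let $\delta^u$ equal $1$ at $u$, equal $-z_v/(1-z_u)$ at each internal proper descendant $v$, and equal $0$ elsewhere. Take a path through $u$, and let $s\ge1-z_u$ be its $z$-weight below $u$. For small $|\theta|$, the vector $z+\theta\delta^u$ is nonnegative, and its weight on this path is
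\[
z_u+\theta+s\Bigl(1-\frac{\theta}{1-z_u}\Bigr)\ \ge\ z_u+\theta+(1-z_u-\theta)\ =\ 1.
\]
The vectors $\delta^u$ are supported on disjoint subtrees. If there were $t+1$ of them, some nonzero linear combination $\delta$ would sum to zero at each of the $t$ levels. Then $z\pm\theta\delta$ would be feasible for small $\theta>0$, which is impossible at a vertex. This proves the claim.

Every topmost node $(p,i)$ has $y_{(p,i)}>0$. Hence some level-$i$ ball $B$ in the support of $x$ contains $p$, and $5B$ contains all leaves below $(p,i)$. Put $B$ into $\cA$ if $z_{(p,i)}\ge1$, and into $\cE$ otherwise.
\end{proof}

\section{Removal of the Extra Centers}\label{sec:removal}

This section proves Theorem~\ref{thm:separated}. Section~\ref{sec:spare} creates the spare balls, and Section~\ref{sec:light} classifies balls as light or heavy. Section~\ref{sec:regions} organizes the heavy balls into regions, and Section~\ref{sec:list} constructs the list of fractional covers. Section~\ref{sec:together} gives the algorithm.

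\subsection{Creating Spare Balls}\label{sec:spare}

A ball $B'=(c',j)$ is a \emph{neighbor} of a different ball $B=(c,i)$ if $j\ge i$ and $d(c,c')\le6r_i$. In that case $B'\subseteq7B$.

A \emph{guess} is a pair $(\cG,\tau)$, where $\cG$ is a family of at most $3t^2$ balls and $\tau\in\{0,\dots,n\}^t$. It determines the remaining clients and budgets
\[
D'=D\setminus7\cG,\qquad \mathbf{k}'=\mathbf{k}-\sz(\cG)-3t\tau.
\]

\begin{lemma}\label{lem:guess}
If $\opt\le1$, there are a guess $(\cG,\tau)$ and a family $\cO$ of balls such that
\begin{enumerate}
\item $\cO$ covers $D'$ and $\sz(\cO)\le\mathbf{k}'$;
\item for every level $j$, each ball of $\cO$ has at most $\tau_j$ neighbors of level $j$ in $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\cG=\emptyset$ and a family $\cO$ of size at most $\mathbf{k}$ that covers $D$. For $j=1,\dots,t$, repeat the following step $3t$ times, stopping if $\cO$ becomes empty. Choose a ball $B\in\cO$ with the most level-$j$ neighbors in $\cO$. Move $B$ from $\cO$ to $\cG$, and delete all neighbors of $B$ from $\cO$.

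All moved and deleted balls are contained in $7\cG$, so the final family $\cO$ covers $D'$. If it is empty, take $\tau=0$. Otherwise, let $\tau_j$ be the largest number of level-$j$ neighbors that a ball of the final family has in that family. The second property then holds by definition.

A ball attaining $\tau_j$ was available in every step, and it had at least $\tau_j$ level-$j$ neighbors at that time. So each of the $3t$ steps for $j$ deleted at least $\tau_j$ balls of level $j$. Deleted balls belong to neither $\cG$ nor the final $\cO$. This gives $\sz(\cO)+\sz(\cG)+3t\tau\le\mathbf{k}$.
\end{proof}

We call a guess as in Lemma~\ref{lem:guess} \emph{successful}.

\subsection{Light and Heavy Balls}\label{sec:light}

Fix any guess. Let $h$ be the least level with $\tau_h\ge1$, and let $h=t+1$ if $\tau=0$. A set $U\subseteq D$ is \emph{$a$-cheap} if $U\cap D'$ has a fractional cover of size at most $a\tau$. This can be tested by linear programming. Subsets of $a$-cheap sets are $a$-cheap, and the union of two $1$-cheap sets is $2$-cheap.

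\begin{definition}\label{def:light}
A ball $B$ is \emph{light} if its level is at least $h$ or if $5B$ is $2$-cheap. It is \emph{heavy} if it is not light and the ring $5B\setminus B$ is $1$-cheap.
\end{definition}

Some balls may be neither light nor heavy. The next lemma shows that we do not need them.

\begin{lemma}\label{lem:classify}
For a successful guess, every ball of $\cO$ is light or heavy.
\end{lemma}

\begin{proof}
Suppose that $B=(c,i)\in\cO$ is not light. Then $i<h$, so $\tau_i=0$. A client of $(5B\setminus B)\cap D'$ lies in another ball $B'=(c',j)\in\cO$, and $d(c,c')\le5r_i+r_j$. If $j<i$, this distance is at most $6r_j$. Then $B$ would be a level-$i$ neighbor of $B'$, contradicting $\tau_i=0$. Hence $j\ge i$, the distance is at most $6r_i$, and $B'$ is a neighbor of $B$. The neighbors of $B$ in $\cO$ thus cover $(5B\setminus B)\cap D'$, and they form a family of size at most $\tau$.
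\end{proof}

The spare balls can replace any $t$ light balls.

\begin{lemma}\label{lem:repair}
Given a family $\cE$ of at most $t$ light balls, one can find in polynomial time a family $\cS$ with $\sz(\cS)\le3t\tau$ and $5\cE\cap D'\subseteq5\cS$.
\end{lemma}

\begin{proof}
Suppose that $\cE$ has $a$ balls of level at least $h$ and $a'$ other balls. For each ball of the first kind, put the level-$h$ ball with the same center into $\cS$.

For each ball $B$ of the second kind, compute a fractional cover of $5B\cap D'$ of size at most $2\tau$. The sum of these covers has size at most $2a'\tau$, so it uses only levels $j$ with $\tau_j\ge1$. Apply Lemma~\ref{lem:round} to this sum and the union of the sets $5B\cap D'$, and add both resulting families to $\cS$.

Now $5\cE\cap D'\subseteq5\cS$. If $\tau_j=0$, then $\cS$ has no ball of level $j$. If $\tau_j\ge1$, it has at most $a+2a'\tau_j+t\le3t\tau_j$ such balls.
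\end{proof}

We will use two geometric properties of heavy balls.

\begin{lemma}\label{lem:geometry}
Let $B=(c,i)$ be heavy.
\begin{enumerate}
\item If $B'=(c',j)$ is heavy, $j\ge i$, and $d(c,c')\le4r_i$, then $d(c,c')\le2r_i$.
\item Every light ball that intersects $B$ has level at least $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first property, suppose that $2r_i<d(c,c')\le4r_i$. Since $r_j\le r_i$, we have $B'\subseteq5B\setminus B$, so $B'$ is $1$-cheap. The ring $5B'\setminus B'$ is also $1$-cheap. Hence $5B'$ is $2$-cheap and $B'$ is light, a contradiction.

For the second property, suppose that a light ball $L$ of level $j<i$ intersects $B$. As $j<i<h$, the set $5L$ must be $2$-cheap. Every client of $5B$ is within distance $r_j+6r_i\le4r_j$ of the center of $L$. So $5B\subseteq5L$ and $B$ is light, again a contradiction.
\end{proof}

\subsection{The Laminar Family of Regions}\label{sec:regions}

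Let $\cL$ be the family of light balls, and let $Y$ be the set of clients of $D'$ that lie in some light ball. An \emph{item} is either a light ball or a singleton $\{p\}$ with $p\in D'\setminus Y$. By Lemma~\ref{lem:geometry}(2), an item that intersects a heavy ball of level $i$ has diameter at most $2r_i$.

For $i\in[t]$, let $\Gamma_i$ be the graph whose vertices are the heavy balls of level at least $i$. Two of them are adjacent if some item intersects both. Note that $\Gamma_j$ is an induced subgraph of $\Gamma_i$ for $j\ge i$.

\begin{definition}
A \emph{region of level $i$} is a connected component $R$ of $\Gamma_i$ that contains a ball of level $i$. We fix one such ball and call it $B_R$. We write $I(R)$ for the set of items that intersect some ball of $R$.
\end{definition}

\begin{lemma}\label{lem:regions}
\begin{enumerate}
\item Every item of $I(R)$ is contained in $5B_R$.
\item Any two regions are nested or disjoint as sets of balls. If $R$ and $R'$ are disjoint, then so are $I(R)$ and $I(R')$.
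\end{enumerate}
\end{lemma}

\begin{proof}
Consider adjacent balls of $\Gamma_i$, of levels $j\le j'$. They intersect a common item, so their centers are at distance at most $r_j+2r_j+r_{j'}\le4r_j$. By Lemma~\ref{lem:geometry}(1), this distance is in fact at most $2r_j\le2r_i$.

Let $B_R=(c,i)$. We show by induction along paths in $\Gamma_i$ that every ball of $R$ has its center within $2r_i$ of $c$. If this holds for one ball, then the center of an adjacent ball is within $4r_i$ of $c$. Lemma~\ref{lem:geometry}(1), applied to $B_R$, improves this to $2r_i$. Consequently, every client in an item of $I(R)$ is within distance $2r_i+r_i+2r_i=5r_i$ of $c$. This proves the first part.

For the second part, let $R$ and $R'$ have levels $i\le j$. The set $R'$ is connected in $\Gamma_i$. So it lies either in $R$ or in another component of $\Gamma_i$. In the latter case, no item intersects both a ball of $R$ and a ball of $R'$.
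\end{proof}

A \emph{selection} is a set $\cH$ of pairwise disjoint regions. We write $I(\cH)=\bigcup_{R\in\cH}I(R)$ and $B_\cH=\{B_R:R\in\cH\}$.

\begin{definition}\label{def:good}
Let $x\in[0,1]^{\cL}$ be a fractional cover of $Y$. A selection $\cH$ is \emph{good for $x$} if $I(\cH)$ contains the item $\{p\}$ for every $p\in D'\setminus Y$, and
\begin{equation}\label{eq:good}
\sz(B_\cH)+\sz\bigl(x[\cL\setminus I(\cH)]\bigr)<\mathbf{k}'+\one.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:dp}
Suppose that all entries of $x$ are multiples of $1/(4n)$. In time $n^{O(t)}$ one can find a selection that is good for $x$, or decide that none exists.
\end{lemma}

\begin{proof}
Give each item a weight in $\mathbb{Z}^{t+1}$. A light ball $B$ of level $j$ has weight $4nx_B\,e_j$, and a singleton $\{p\}$ with $p\in D'\setminus Y$ has weight $e_{t+1}$. Write $w(\cdot)$ for total weight. The \emph{profile} of a selection $\cH$ is the pair $(\sz(B_\cH),w(I(\cH)))$. It determines whether $\cH$ is good. Its $2t+1$ coordinates are integers in $[0,4n^2]$, so there are $n^{O(t)}$ profiles. By Lemma~\ref{lem:regions}(2), the profile of $\cH$ is the sum of the profiles of its regions.

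The at most $nt$ regions form a forest under inclusion. Let $T(R)$ be the set of profiles of selections whose regions are all contained in $R$. Then $T(R)$ consists of the profile of $\{R\}$ together with the Minkowski sum of the sets $T(R')$ over the children $R'$ of $R$, where an empty sum is $\{0\}$. We compute these sets bottom-up, adding one child at a time and storing one selection per profile. The Minkowski sum over the roots gives the profiles of all selections.
\end{proof}

\subsection{A Short List of Fractional Covers}\label{sec:list}

It remains to find a cover $x$ that has a good selection. The following lemma is the key step. The list in it does not depend on the set $W$, and the proof does not use the metric. Optimizing over a grid of prices is a standard way to approximate a convex Pareto curve; see, e.g.,~\cite{DY08}. What we need in addition is that one list serves every residual instance.

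\begin{lemma}\label{lem:list}
In time $n^{O(t^2)}$ one can compute a list $\cX\subseteq[0,1]^{\cL}$ of fractional covers of $Y$, with all entries multiples of $1/(4n)$, that has the following property. Let $W\subseteq Y$, and let $\cL_W$ be the family of light balls disjoint from $W$. If a family $\cA^*\subseteq\cL$ covers $Y\setminus W$, then some $x\in\cX$ satisfies
\[
\sz\bigl(x[\cL_W]\bigr)<\sz(\cA^*)+\one.
\]
\end{lemma}

\begin{proof}
Let $P\subseteq[0,1]^{\cL}$ be the polytope of fractional covers of $Y$. It is nonempty by the definition of $Y$. Put $N=4(t+1)n$. A \emph{grid vector} is a probability vector whose entries are multiples of $1/N$. Every probability vector with at most $t+1$ entries is within $\ell_1$-distance $(t+1)/N=1/(4n)$ of a grid vector.

\paragraph{Construction.}
For each grid vector $\lambda\in\mathbb{R}^t$, compute a point $x^\lambda\in P$ that minimizes $\lambda\cdot\sz(x)$. For every choice of grid vectors $\lambda^0,\dots,\lambda^t\in\mathbb{R}^t$ and $\mu\in\mathbb{R}^{t+1}$, form $\sum_{s=0}^t\mu_s x^{\lambda^s}$. Round its entries up to multiples of $1/(4n)$ and add the result to $\cX$. All these vectors lie in $P$, and there are $N^{O(t^2)}=n^{O(t^2)}$ of them.

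\paragraph{One price vector at a time.}
Fix $W$ and $\cA^*$. Put $b=\sz(\cA^*)$ and $v^\lambda=\sz(x^\lambda[\cL_W])$. These vectors lie in $[0,n]^t$.

Add the indicator vector of $\cA^*$ to $x^\lambda[\cL\setminus\cL_W]$, and cap all entries at $1$. The result covers $W$, since no ball containing a client of $W$ lost any weight. It covers $Y\setminus W$ through $\cA^*$. So it lies in $P$, and its size is at most $\sz(x^\lambda)-v^\lambda+b$. The optimality of $x^\lambda$ gives
\begin{equation}\label{eq:exchange}
\lambda\cdot(v^\lambda-b)\le0\qquad\text{for every grid vector }\lambda.
\end{equation}

\paragraph{All levels at once.}
Let $\pi\in\mathbb{R}^t$ be any probability vector, and let $\lambda$ be a grid vector with $\|\pi-\lambda\|_1\le1/(4n)$. By~\eqref{eq:exchange},
\[
\pi\cdot(v^\lambda-b)\ \le\ \|\pi-\lambda\|_1\,\|v^\lambda-b\|_\infty\ \le\ \tfrac14 .
\]
Consider the finite zero-sum game in which the minimizer picks a grid vector $\lambda$, the maximizer picks a level $j$, and the payoff is $v^\lambda_j-b_j$. We have just shown that every mixed strategy of the maximizer has a reply with payoff at most $1/4$. By the minimax theorem, some convex combination of the vectors $v^\lambda$ is at most $b+\frac14\one$. By Carath\'eodory's theorem, we may write it as $\sum_{s=0}^t\mu'_s v^{\lambda^s}$.

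Replace $\mu'$ by a grid vector $\mu$ within $\ell_1$-distance $1/(4n)$. This changes each coordinate of the combination by at most $1/4$. Let $x\in\cX$ be the vector built from $\lambda^0,\dots,\lambda^t$ and $\mu$. There are at most $n$ balls per level, so rounding the entries adds at most another $1/4$ at each level. Hence $\sz(x[\cL_W])\le b+\frac34\one$.
\end{proof}

\begin{lemma}\label{lem:exists}
For a successful guess, some $x\in\cX$ has a good selection.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:classify}, $\cO$ splits into a family $\cO_L$ of light balls and a family $\cO_H$ of heavy balls. Each ball of $\cO_H$ belongs to a region of its own level. Let $\cH$ consist of the inclusion-maximal regions among these. Then $\cH$ is a selection, $\sz(B_\cH)\le\sz(\cO_H)$, and $I(\cH)$ contains every item that intersects a ball of $\cO_H$.

A client $p\in D'\setminus Y$ lies in no light ball, so it lies in a ball of $\cO_H$. Hence $\{p\}\in I(\cH)$.

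Let $W$ be the set of clients of $Y$ covered by $\cO_H$. The family $\cO_L$ covers $Y\setminus W$, so Lemma~\ref{lem:list} gives $x\in\cX$ with $\sz(x[\cL_W])<\sz(\cO_L)+\one$. Since $\cL\setminus I(\cH)\subseteq\cL_W$,
\[
\sz(B_\cH)+\sz\bigl(x[\cL\setminus I(\cH)]\bigr)\ <\ \sz(\cO_H)+\sz(\cO_L)+\one\ \le\ \mathbf{k}'+\one.\qedhere
\]
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
\textbf{Algorithm for a separated instance.}

\medskip\noindent For every guess $(\cG,\tau)$ with $\mathbf{k}'\ge0$:
\begin{enumerate}
\item Compute the light balls, the heavy balls, the regions, and the list $\cX$.
\item For each $x\in\cX$, search for a good selection $\cH$ using Lemma~\ref{lem:dp}. If no $x$ has one, go to the next guess. Otherwise fix such a pair $(x,\cH)$.
\item Apply Lemma~\ref{lem:round} to $x[\cL\setminus I(\cH)]$ and $Z=D'\setminus5B_\cH$, obtaining $\cA$ and $\cE$.
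\item Apply Lemma~\ref{lem:repair} to $\cE$, obtaining $\cS$.
\item Return $\cG\cup B_\cH\cup\cA\cup\cS$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:separated}]
There are $n^{O(t^2)}$ guesses, and each takes time $n^{O(t^2)}$. By Lemmas~\ref{lem:guess} and~\ref{lem:exists}, some guess reaches Step~3. We show that any guess that does so yields a valid solution, whether or not it is successful.

\paragraph{The steps are well defined.}
Let $p\in Z$. By Lemma~\ref{lem:regions}(1), no item of $I(\cH)$ contains $p$. As $\cH$ is good, this implies $p\in Y$. It also implies that all light balls containing $p$ belong to $\cL\setminus I(\cH)$. Hence $x[\cL\setminus I(\cH)]$ is a fractional cover of $Z$. The balls of $\cE$ lie in its support, so they are light and Lemma~\ref{lem:repair} applies.

\paragraph{Dilation.}
We have $D\setminus D'=7\cG$ and $D'\setminus Z\subseteq5B_\cH$. Moreover,
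\[
Z\ \subseteq\ 5\cA\cup(5\cE\cap D')\ \subseteq\ 5\cA\cup5\cS.
\]
So the dilation is at most $7$.

\paragraph{Budgets.}
By Lemma~\ref{lem:round} and~\eqref{eq:good}, $\sz(B_\cH)+\sz(\cA)<\mathbf{k}'+\one$. Both sides are integer vectors, so $\sz(B_\cH)+\sz(\cA)\le\mathbf{k}'$. The size of the output is therefore at most $\sz(\cG)+\mathbf{k}'+3t\tau=\mathbf{k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quasi}]
For the first part, the rounding in Section~\ref{sec:prelim} leaves at most $\log_2\Delta+2$ classes.

For the second part, let $\rho\in\mathbb{R}^k$ be an optimal radius vector. Guess its largest entry $\rho_{\max}$ among zero and the client--center distances. Put $\eps'=\eps/7$ and $\ell=\lceil\log_2(k/\eps')\rceil$. Round each entry of $\rho$ up to the nearest value $\rho_{\max}2^{-i}$ with $0\le i\le\ell$. The rounded vector is at most $2\rho+(\eps'\rho_{\max}/k)\one$. By monotonicity, symmetry, and the triangle inequality, its norm is at most
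\[
2\|\rho\|+\eps'\rho_{\max}\|e_1\|\le(2+\eps')\|\rho\|.
\]
Guess how often each rounded value occurs; there are at most $(k+1)^{\ell+1}$ possibilities. The correct guess gives a separated instance with $\opt\le1$ and at most $\ell+1$ classes. Theorem~\ref{thm:separated} then yields a cover of norm at most $7(2+\eps')\|\rho\|=(14+\eps)\|\rho\|$. We return the best cover found.
\end{proof}

\appendix

\section{The Exponent Must Depend on $t$}\label{sec:hardness}

\begin{proof}[Proof of Theorem~\ref{thm:hardness}]
Fix an integer $\alpha\ge1$. We reduce from Multicolored Clique: given a graph with vertex classes $V_1,\dots,V_s$, decide whether it has a clique with one vertex in each class. This problem is $\mathrm{W}[1]$-hard with parameter $s$~\cite{FHRV09}. We may assume $s\ge3$.

\paragraph{A system of inequalities.}
Number the vertices of each class by distinct integers in $[\nu]$. Let $q=\binom s2$, and let $m$ be the number of edges between different classes. We may assume $m\ge q$. A set $Q$ of $q$ such edges is the edge set of a multicolored clique exactly when two conditions hold:
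\begin{itemize}
\item $Q$ has one edge between each pair of classes;
\item for all distinct $a,b,b'$, the edges of $Q$ from $V_a$ to $V_b$ and from $V_a$ to $V_{b'}$ have endpoints in $V_a$ with the same number.
\end{itemize}
These are $O(s^3)$ linear equations in the indicator vector of $Q$, with coefficients in $[-\nu,\nu]$ and right-hand sides in $\{0,1\}$. Write each as two inequalities. Using $|Q|=q$, add $\nu$ to every coefficient and $q\nu$ to every right-hand side. With $M=2\nu$, we obtain $\ell=O(s^3)$ conditions
\begin{equation}\label{eq:knapsack}
\sum_{u\in Q}A_{u,j}\le C_j\qquad(j\in[\ell]),
\end{equation}
with integers $0\le A_{u,j}\le M$ and $0\le C_j\le qM$. Put $A_{u,0}=C_0=0$.

\paragraph{The instance.}
The levels are $0,\dots,\ell$, with radii $r_j=(\alpha+1)^{\ell-j}$. The budgets are $k_0=m-q$ and $k_j=qM+C_j-C_{j-1}\ge0$ for $j\ge1$. Let $k$ be their sum.

Each edge $u$ has a \emph{block} of points. For each $j\in[\ell]$, this block contains $M+A_{u,j}-A_{u,j-1}\ge0$ \emph{groups} of level $j$. Such a group consists of $k+1$ points at mutual distance $r_j$. Points in different groups of one block are at distance $r_0$, and points in different blocks are at distance $(\alpha+1)r_0$. This is an ultrametric of polynomial size, and we let $F=D$ be the set of all points.

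The blocks of a set $Q$ of $q$ edges contain $qjM+\sum_{u\in Q}A_{u,j}$ groups of level at most $j$. Also $k_1+\dots+k_j=qjM+C_j$. So~\eqref{eq:knapsack} says that, for each $j$, these blocks have at most $k_1+\dots+k_j$ groups of level at most $j$.

\paragraph{Completeness.}
Suppose that $Q$ satisfies~\eqref{eq:knapsack}. Cover each of the other $m-q$ blocks by a level-$0$ ball. Process the groups in the blocks of $Q$ in increasing order of level. By the counting above, each group of level $j$ can be given its own ball of a level in $\{1,\dots,j\}$. Hence $\opt\le1$.

\paragraph{Soundness.}
Suppose that some solution has dilation at most $\alpha$. A dilated level-$0$ ball stays within one block. So there is a set $Q$ of $q$ edges whose blocks meet no such ball. For $i\ge1$, a dilated level-$i$ ball has radius less than $r_{i-1}$. It stays within one group, and it covers only its center if that group has level less than $i$. A group has more than $k$ points. Hence every group of level $j$ in the blocks of $Q$ contains the center of a ball of a level in $\{1,\dots,j\}$, and $Q$ satisfies~\eqref{eq:knapsack}.

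An $\alpha$-approximation thus decides Multicolored Clique, and the instance has $O(s^3)$ radii.
\end{proof}

\begin{thebibliography}{BGHLWW26}

\bibitem[AAKZ20]{AAKZ20}
G.~Anegg, H.~Angelidakis, A.~Kurpisz, and R.~Zenklusen.
A technique for obtaining true approximations for $k$-center with covering constraints.
In \emph{IPCO}, 2020.

\bibitem[ABZ17]{ABZ17}
D.~Adjiashvili, A.~Baggio, and R.~Zenklusen.
Firefighting on trees beyond integrality gaps.
In \emph{SODA}, 2017.

\bibitem[Ban20]{Ban20}
S.~Bandyapadhyay.
On perturbation resilience of non-uniform $k$-center.
In \emph{APPROX}, 2020.

\bibitem[BGHLWW26]{BGHLWW26}
J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang.
$k$-Clustering via iterative randomized rounding.
arXiv:2604.06046, 2026.

\bibitem[BNZ25]{BNZ25}
J.~Blauth, C.~N\"obel, and R.~Zenklusen.
Toward optimal approximations for resource-minimization for fire containment on trees and non-uniform $k$-center.
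Preprint, 2025.

\bibitem[CGK16]{CGK16}
D.~Chakrabarty, P.~Goyal, and R.~Krishnaswamy.
The non-uniform $k$-center problem.
In \emph{ICALP}, 2016.

\bibitem[CGLSS25]{CGLSS25}
V.~Cohen-Addad, F.~Grandoni, E.~Lee, C.~Schwiegelshohn, and O.~Svensson.
A $(2+\eps)$-approximation algorithm for metric $k$-median.
In \emph{STOC}, 2025.

\bibitem[CN21]{CN21}
D.~Chakrabarty and M.~Negahbani.
Robust $k$-center with two types of radii.
In \emph{IPCO}, 2021.

\bibitem[DY08]{DY08}
I.~Diakonikolas and M.~Yannakakis.
Succinct approximate convex Pareto curves.
In \emph{SODA}, 2008.

\bibitem[FHRV09]{FHRV09}
M.~R.~Fellows, D.~Hermelin, F.~Rosamond, and S.~Vialette.
On the parameterized complexity of multiple-interval graph problems.
\emph{Theoretical Computer Science}, 410, 2009.

\bibitem[Gon85]{Gon85}
T.~F.~Gonzalez.
Clustering to minimize the maximum intercluster distance.
\emph{Theoretical Computer Science}, 38, 1985.

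\bibitem[HKS25]{HKS25}
M.~G.~Herold, E.~Kipouridis, and J.~Spoerhase.
Clustering to minimize cluster-aware norm objectives.
In \emph{SODA}, 2025.

\bibitem[HS86]{HS86}
D.~S.~Hochbaum and D.~B.~Shmoys.
A unified approach to approximation algorithms for bottleneck problems.
\emph{Journal of the ACM}, 33, 1986.

\bibitem[IV22]{IV22}
T.~Inamdar and K.~Varadarajan.
Non-uniform $k$-center and greedy clustering.
In \emph{SWAT}, 2022.

\bibitem[JRSS22]{JRSS22}
X.~Jia, L.~Rohwedder, K.~Sheth, and O.~Svensson.
Towards non-uniform $k$-center with constant types of radii.
In \emph{SOSA}, 2022.

\bibitem[JSS20]{JSS20}
X.~Jia, K.~Sheth, and O.~Svensson.
Fair colorful $k$-center clustering.
In \emph{IPCO}, 2020.

\bibitem[LS16]{LS16}
S.~Li and O.~Svensson.
Approximating $k$-median via pseudo-approximation.
\emph{SIAM Journal on Computing}, 45, 2016.

\bibitem[OAI26]{OAI26}
OpenAI.
The approximation threshold for metric $k$-median.
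Preprint, \texttt{github.com/openai/math}, September 2026.

\end{thebibliography}
\end{document}
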